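# A proof of the Schoen–Marques–Neves conjecture on the index of minimal hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a closed Riemannian manifold of positive Ricci curvature, of any dimension, the first Betti number of a closed embedded minimal hypersurface is bounded linearly by its Morse index. Its volume is also bounded in terms of the index. In an arbitrary closed manifold, the first Betti number is at most a constant times the sum of index and volume. In ambient dimension at most six, the same bound holds for the total curvature and for all Betti numbers.

## 1. Introduction

Throughout, $(M^{n+1},g)$ is a closed connected Riemannian manifold, $n\ge2$, and $\Sigma\subset M$ is a closed smoothly embedded minimal hypersurface. It may be disconnected, nonorientable or one-sided. We write $|\Sigma|$ for its volume, $\operatorname{Ind}\Sigma$ for its Morse index, and $A$ for its second fundamental form.

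Schoen and Marques–Neves conjectured that if $\operatorname{Ric}_M>0$, then $b_1(\Sigma;\mathbb R)\le C(M,g)\operatorname{Ind}\Sigma$; see [Ma, Ne, ACS].

### Previous results

- Following Ros [Ro], the conjecture was proved for special ambient metrics: round spheres by Savo [Sa1], compact rank one symmetric spaces and other examples by Ambrozio–Carlotto–Sharp [ACS], and further families by Gorodski–Mendes–Radeschi [GMR].
- For $n\le6$, Song [So] proved $\sum_j b_j(\Sigma)\le C(1+\operatorname{Ind}\Sigma)$, with $C$ depending also on an upper bound for $|\Sigma|$. Buzano–Sharp [BS] bounded $\int|A|^n$ by an unspecified function of index and volume.
- For $n=2$, Chodosh–Ketover–Maximo [CKM] bounded area and genus in terms of the index in positive scalar curvature. Caniato [Ca] recently made these bounds linear, and proved the conjecture, for orientable two-sided surfaces. He also proved $b_1\le C(\operatorname{Ind}\Sigma+|\Sigma|)$ in every closed three-manifold. His method uses Riemann–Roch, and he asks whether the last bound holds for all Betti numbers when $3\le n\le6$.
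- Maximo–Reiser–Semola [MRS] showed that for $n\ge3$ the constant cannot depend only on $n$.

To my knowledge, the conjecture was open for general metrics for every $n\ge3$.

### New results

All constants below depend only on $(M,g)$.

**Theorem A.** *If $\operatorname{Ric}_M>0$, then for every $n\ge2$,*
$$b_1(\Sigma;\mathbb R)\le C(1+\operatorname{Ind}\Sigma),\qquad |\Sigma|+\int_\Sigma|A|^2\le C(1+\operatorname{Ind}\Sigma)^{3/(n+1)}.$$
*If $\Sigma$ is two-sided, then $\operatorname{Ind}\Sigma\ge1$, and hence $b_1(\Sigma;\mathbb R)\le 2C\operatorname{Ind}\Sigma$.*

This proves the conjecture. The additive $1$ is necessary for one-sided hypersurfaces. For example, in the round lens space $L(4,1)$, an area minimizer in the nonzero class of $H_2(\,\cdot\,;\mathbb Z_2)$ is stable, nonorientable and not a projective plane, so it has $b_1\ge1$.

Theorem A also removes the volume hypothesis from Sharp's compactness theorem in positive Ricci curvature [Sh].

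**Theorem B.** *For every $(M,g)$ and every $n\ge2$,*
$$b_1(\Sigma;\mathbb R)\le C(\operatorname{Ind}\Sigma+|\Sigma|).$$

**Theorem C.** *For every $(M,g)$ with $2\le n\le5$ and every field $\mathbb F$,*
$$\int_\Sigma|A|^n+\sum_{j=0}^n b_j(\Sigma;\mathbb F)\le C(\operatorname{Ind}\Sigma+|\Sigma|).$$

Theorem C answers Caniato's question for $n=3,4,5$. I do not settle its case $n=6$. The new content of all three theorems is for $n\ge3$; a short proof for $n=2$ is included for completeness.

### Method

Our use of Bochner's formula resembles the approach of Colombo–Onti [CO], which builds on Savo [Sa2]. They split the Bochner–Weitzenböck operator of a hypersurface into an ambient part and an explicit extrinsic part, and turn a lower bound for the extrinsic part into a bound on Betti numbers. They control the extrinsic part pointwise, by convexity or pinching. We control it in an integral sense, using embeddedness and the index.

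1. Where another sheet of $\Sigma$ is close, the normal injectivity radius is almost a positive supersolution of the Jacobi equation. Only the remaining *thick* part can support harmonic forms (§§3–4).
2. $M$ is covered by at most $C(1+\operatorname{Ind}\Sigma)$ stable balls and annuli. In each of them, a harmonic form has little energy where the curvature is very large (§§5–6).
3. What remains of the extrinsic part is a potential $U$ with $\int U^{n/2}\le C(1+\operatorname{Ind}\Sigma)$. The Cwikel–Lieb–Rozenblum inequality then counts harmonic forms (§7).

Step 1 is related to the two-point arguments of Andrews [An] and Brendle [Br]. Counting disjoint unstable regions follows Song [So], and the covering uses the idea of compressed net trees [HM]. The local estimates adapt Schoen–Simon–Yau [SSY] and Cao–Shen–Zhu [CSZ].

## 2. Notation and standard facts

Constants $c,C>0$ never depend on $\Sigma$. The operators $\nabla,\Delta$ are those of $\Sigma$, while balls $B(x,r)$ and distances are those of $M$. With $N$ a local unit normal, put
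$$k=\operatorname{Ind}\Sigma,\qquad \alpha=(1+|A|^2)^{1/2},\qquad V=|A|^2+\operatorname{Ric}_M(N,N),$$
$$\mathcal E_D(f)=\int_D(|\nabla f|^2+\alpha^2f^2),\qquad \mathcal E=\mathcal E_\Sigma .$$
Fix $r_0\le1$ smaller than one tenth of the convexity radius of $M$. By the monotonicity formula, $|\Sigma|\ge c$.

An open set $O\subset M$ is *stable* if the second variation is nonnegative on normal fields compactly supported in $\Sigma\cap O$. There are at most $k$ pairwise disjoint unstable sets. A properly embedded hypersurface in a ball is two-sided. So if $O$ is stable and lies in a ball of radius $r_0$, then $\int Vz^2\le\int|\nabla z|^2$ for all $z\in H^1_0(\Sigma\cap O)$.

**Bochner splitting.** On one-forms, the splitting of [Sa2, CO] is the Gauss equation
$$\operatorname{Ric}_\Sigma=\mathcal B_{\rm res}+(\operatorname{tr}A)A-A^2,\qquad|\mathcal B_{\rm res}|\le C.$$
Since $\operatorname{tr}A=0$,
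$$\operatorname{Ric}_\Sigma\ge-\tfrac{n-1}{n}\alpha^2-C.\tag{2.1}$$

**Codazzi and Simons.** We have
$$|\operatorname{div}A|\le C,\qquad \tfrac12\Delta\alpha^2\ge|\nabla A|^2-\alpha^4-C\alpha^2.\tag{2.2}$$
For $0<\kappa<2/n$, the refined Kato inequality of [SSY] gives $|\nabla A|^2\ge(1+\kappa)|\nabla\alpha|^2-C_\kappa$. Hence
$$\alpha\Delta\alpha\ge\kappa|\nabla\alpha|^2-(\alpha^2+C_\kappa)\alpha^2.\tag{2.3}$$

**Eigenvalue counting.** Fix an isometric embedding $M\subset\mathbb R^m$. The Euclidean mean curvature of $\Sigma$ is at most $C$, and its Euclidean second fundamental form is at most $C\alpha$. For $n\ge3$, the Michael–Simon inequality [MS] gives $\|u\|^2_{2n/(n-2)}\le C\int(|\nabla u|^2+u^2)$. This Sobolev inequality implies the Cwikel–Lieb–Rozenblum bound [LS]: for bounded $U\ge0$,
$$\#\{\text{negative eigenvalues of }-\Delta+1-U\}\le C\int_\Sigma U^{n/2}.\tag{2.4}$$

## 3. The normal injectivity radius

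Let $\hat\Sigma\to\Sigma$ be the double cover by unit normals. Define
$$\hat d(x,N)=\max\{t\le r_0:\operatorname{dist}(\exp_x(tN),\Sigma)=t\},\qquad d(x)=\min_\pm\hat d(x,\pm N).$$
These truncated cut distances are positive and continuous.

**Lemma 1.** *For every $x\in\Sigma$, the set $\Sigma\cap B(x,c\,d(x))$ has volume at most $Cd(x)^n$, and on it $|\nabla^jA|\le Cd(x)^{-1-j}$ for $j=0,1,2$.*

*Proof.* Rescale so that $d(x)=1$. Take normal coordinates $z=(z',t)$ at $x$ with $T_x\Sigma=\{t=0\}$. The rescaled metric has uniform smooth bounds on the unit ball. The open unit balls centred at $\exp_x(\pm N)$ miss $\Sigma$, so $|t|\le C|z|^2$ on $\Sigma\cap\{|z|\le1/2\}$.

We work in a small ball of fixed radius. There $\zeta=(|z|^2-3nt^2)^{1/2}$ satisfies $\zeta=|z|(1+O(|z|^2))$ and $\nabla\zeta=\nabla|z|+O(|z|)$ on $\Sigma$. Along $\Sigma$, the ambient gradients of $|z|$ and $t$ are orthonormal up to $O(|z|)$. The squares of their normal components therefore sum to at most $1+C\zeta$. Hence
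$$|\nabla\zeta|^2+|\nabla t|^2\ge1-C\zeta.\tag{3.1}$$
Minimality and (3.1) give
$$\tfrac12\Delta\zeta^2\le n+C\zeta-3n|\nabla t|^2\le(n+C\zeta)|\nabla\zeta|^2-|\nabla t|^2 .$$

Put $I(s)=\int_{\zeta<s}|\nabla\zeta|^2$ and $E(s)=\int_{\zeta<s}|\nabla t|^2$. The divergence theorem and the coarea formula give $sI'\le(n+Cs)I-E$, that is,
$$(e^{-Cs}s^{-n}I)'\le-e^{-Cs}s^{-n-1}E .$$
As $s\to0$, $s^{-n}I(s)$ tends to the volume $\omega_n$ of the unit $n$-ball. Thus $I(s)\le e^{Cs}\omega_ns^n$, and integrating from $s$ to $2s$ gives $E(s)\le Cs^n$. By (3.1), $|\Sigma\cap B(x,s)|\le Cs^n$.

Now integrate $|\nabla t|^2=\frac12\Delta t^2-t\Delta t$ against an ambient cutoff at scale $s$. Since $|t|\le Cs^2$ and $|\Delta t|\le C$ on its support, we get $E(s)\le Cs^{n+2}$. Using (3.1) again,
$$|\Sigma\cap B(x,s)|\le(1+Cs)\,\omega_ns^n.$$
For a fixed small $s$, Allard's theorem [Al] shows that $\Sigma$ is a single graph with uniform $C^{1,1/2}$ bounds in a ball of definite radius about $x$. Schauder estimates finish the proof. ∎

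The normal exponential map is injective on normal vectors at $x$ of length less than $c\,d(x)$, as $x$ ranges over $\Sigma$. By Lemma 1 its Jacobian there is at least $1/2$ if $c$ is small. Therefore, for $o\in M$ and $t>0$,
$$\int_{\Sigma\cap B(o,t)}\min(d,t)\le Ct^{n+1},\qquad\int_\Sigma d\le C.\tag{3.2}$$

## 4. The thin part is almost stable

Define the *thick part* $T_\varepsilon=\{x\in\Sigma: d(x)\alpha(x)\ge\varepsilon\}$.

**Proposition 2.** *For every $\eta>0$ there are $\varepsilon,C>0$, depending only on $\eta$ and $(M,g)$, such that for all $f\in C^\infty(\Sigma)$,*
$$\int_\Sigma Vf^2\le\int_\Sigma|\nabla f|^2+\eta\,\mathcal E(f)+C\int_{T_\varepsilon}\alpha^2f^2 .$$

*Proof.* Let $\varepsilon<r_0$ be small. In this proof, $C$ and $O(\cdot)$ are independent of $\varepsilon$. On $\hat\Sigma$ the shape operator $A=-\nabla N$ is globally defined. Put
$$w=\min(\hat d,\varepsilon/\alpha),\qquad Y=\nabla\log w,\qquad P=(I+2wA)^2=I+O(\varepsilon).$$

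**Step 1: $w$ is semiconcave.** Fix $(x,N)$ with $w<\varepsilon/\alpha$. Identify tangent spaces along $t\mapsto\exp_x(tN)$ by parallel transport. The differential of $x\mapsto\exp_x(tN)$ is the Jacobi tensor $J(t)$, with $J(0)=I$ and $J'(0)=-A$. It has the form
$$J=I-tA+t^2E_1+t^3E_2A,\tag{4.1}$$
where $E_1,E_2$ are smooth in $(t,x,N)$ and determined by $M$. In particular, $J$ is invertible for $t\le\varepsilon/\alpha$.

So the cut point $p=\exp_x(wN)$ is not focal. There is therefore a second minimizing geodesic of length $w$ from a point $y\in\Sigma$ to $p$. Let $e$ and $\nu$ be the unit velocities at $p$ of the geodesics from $x$ and $y$, and put $\mu=\langle e,\nu\rangle<1$. By the implicit function theorem, the equation
$$\operatorname{dist}(\exp_{x'}(uN),y')=u$$
defines a smooth function $u(x',y')$ near $(x,y)$ with $u(x,y)=w$. For $t$ slightly larger than $u$, we have $\operatorname{dist}(\exp_{x'}(tN),y')<t$. Hence
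$$w(x',N)\le u(x',y').\tag{4.2}$$

For a fixed $\Sigma$, the quantity $1-\mu$ has a positive lower bound. Otherwise, pairs of distinct normal vectors with equal exponential images would converge to a single nonfocal vector, contradicting local injectivity.

Thus at every point the continuous function $w$ is touched from above by $\varepsilon/\alpha$ or by some $u(\cdot,y)$, with Hessian bounded in terms of $\Sigma$. So $w$ is semiconcave. Consequently it is Lipschitz and twice differentiable almost everywhere, and the singular part of its distributional Hessian is nonpositive.

**Step 2: a pointwise inequality.** We claim that almost everywhere on $\{w<\varepsilon/\alpha\}$,
$$w^{-1}\langle P,\nabla^2w\rangle\le-V+C\varepsilon\big(\alpha^2+|Y|^2+w^2|\nabla A|^2\big).\tag{4.3}$$

Work at a point of twice differentiability, and evaluate $J,J'$ at $t=w$. Let $e_i$ be an orthonormal basis of $T_x\Sigma$, and put $X_i=(I+2wA)e_i$. Let $\mathcal R$ be the reflection of $T_pM$ that exchanges $e$ and $\nu$.

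Let $x_i(s)$ be the geodesic of $\Sigma$ from $x$ with velocity $X_i$. Let $y_i(s)$ be the geodesic of $\Sigma$ from $y$ whose velocity is the parallel transport of $\mathcal Re_i$ from $p$ to $y$. These velocities form an orthonormal basis of $T_y\Sigma$. Put
$$u_i(s)=u(x_i(s),y_i(s)),\qquad p_i(s)=\exp_{x_i(s)}(u_i(s)N).$$
Then $u_i=\operatorname{dist}(y_i,p_i)$. By (4.2), at $s=0$,
$$\dot u_i=\langle\nabla w,X_i\rangle,\qquad\langle P,\nabla^2w\rangle\le\sum_i\ddot u_i.$$

We have $\dot p_i=JX_i+\dot u_ie$, and the first variation of length gives $\dot u_i=\langle\dot p_i,\nu\rangle$. So $\mathcal R$ fixes $\dot p_i$, and
$$\dot p_i=\mathcal RJX_i+\dot u_i\nu .$$
Put $\nu^h=\nu-\mu e$ and $\xi=|\nu^h|/(1-\mu)$. Then $\nabla w=J^T\nu^h/(1-\mu)$, so $|\dot u_i|\le C\xi$ and $\xi\le2w|Y|$. Also,
$$\frac1{1-\mu}=\frac{1+\xi^2}2,\qquad\frac{-\mu}{1-\mu}=\frac{1-\xi^2}2,\qquad|\nu+e|=\frac{2\xi}{\sqrt{1+\xi^2}}.\tag{4.4}$$

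In Fermi coordinates the metric is $dt^2+g_t$ with $g_t=J(t)^TJ(t)$. Let $\Gamma$ be the difference between the Levi-Civita connections of $g_w$ and $g_0$, where $w$ denotes the fixed value $w(x,N)$. The covariant acceleration of $p_i$ is
$$\ddot p_i=\big(\ddot u_i-\langle J'X_i,JX_i\rangle\big)e+J\Gamma(X_i,X_i)+2\dot u_iJ'X_i .\tag{4.5}$$
Differentiating (4.1) along $\Sigma$ gives $\nabla g_t=-2t\nabla A+O(t^2\alpha+t^2\alpha|\nabla A|)$. The leading term of $\sum_i\Gamma(X_i,X_i)$ is therefore $-2w\operatorname{div}A+w\nabla\operatorname{tr}A=O(w)$, and
$$\Big|\sum_i\Gamma(X_i,X_i)\Big|\le C(w+w^2\alpha|\nabla A|).\tag{4.6}$$
Moreover $JX_i=e_i+wAe_i+O(w^2\alpha^2)$ and $J'=-A-wR(\cdot,N)N+O(w^2\alpha)$. Since $\operatorname{tr}A=0$,
$$S_1:=\sum_i\langle J'X_i,JX_i\rangle=-3w|A|^2-w\operatorname{Ric}_M(N,N)+O(w^2\alpha^3).$$

Next apply the second variation formula to the geodesic from $y$ to $p$. Bound the index form from above using the field that interpolates linearly, in a parallel frame, between $\mathcal Re_i$ and $\mathcal RJX_i$. The boundary terms at $y$ sum to zero by minimality. We get $\sum_i\ddot u_i\le\sum_i\langle\ddot p_i,\nu\rangle+S_2$, where
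$$\begin{aligned}S_2&=w^{-1}\sum_i|JX_i-e_i|^2-w\operatorname{Ric}_M(\nu,\nu)+O(w^2\alpha)\\&=w|A|^2-w\operatorname{Ric}_M(N,N)+O(w^2\alpha^3+w|\nu+e|).\end{aligned}$$
Substituting (4.4)–(4.6) and using $w\alpha\le\varepsilon$,
$$\begin{aligned}\sum_i\ddot u_i&\le\tfrac{1-\xi^2}2S_1+\tfrac{1+\xi^2}2S_2+C\xi(w+w^2\alpha|\nabla A|)+C\alpha\xi^2\\&\le-wV+C\big(w^2\alpha^3+\alpha\xi^2+w\xi+w^2\alpha\xi|\nabla A|\big).\end{aligned}$$
Divide by $w$ and use $\xi\le2w|Y|$. This gives (4.3).

**Step 3: integration.** A star denotes composition with $(x,N)\mapsto(x,-N)$. Fix a smooth nonincreasing $\ell:\mathbb R\to[0,1]$ with $\ell(t)+\ell(-t)=1$ and $\ell(t)=0$ for $t\ge1$. Put
$$\lambda=\ell(\log w-\log w^*),\qquad\Theta^2=\lambda|Y|^2+\lambda^*|Y^*|^2,\qquad\underline w=\min(w,w^*).$$
Then $\lambda+\lambda^*=1$, and $\Theta,\underline w$ are functions on $\Sigma$. On $\{\lambda>0\}$ we have $w\le3\underline w$.

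Suppose $\lambda>0$ and $w=\varepsilon/\alpha$ at a point of twice differentiability. The point lies over $T:=T_{\varepsilon/3}$, so Lemma 1 gives $|\nabla^jA|\le C_\varepsilon\alpha^{1+j}$ there. Since $\varepsilon/\alpha$ touches $w$ from above, $w^{-1}\langle P,\nabla^2w\rangle\le C_\varepsilon\alpha^2$. Thus (4.3) holds almost everywhere on $\{\lambda>0\}$ once $C_\varepsilon\alpha^2\mathbf 1_T$ is added to its right side.

Multiply this inequality by $f^2\lambda$ and integrate over $\hat\Sigma$. By Step 1 and $P>0$, the left side is at least
$$\int_{\hat\Sigma}\Big(f^2\lambda P(Y,Y)-2f\lambda P(\nabla f,Y)-f^2\lambda\langle\operatorname{div}P,Y\rangle+f^2|\ell'|P(Y-Y^*,Y)\Big).$$
By (2.2), $|\operatorname{div}P|\le C\varepsilon(1+|Y|+w|\nabla A|)$. Since $\ell'$ is even, the last integrand, summed over the two normals, is at least
$$f^2|\ell'|\Big(|Y-Y^*|^2-C\varepsilon|Y-Y^*|(|Y|+|Y^*|)\Big)\ge-C\varepsilon f^2\Theta^2 .$$
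Here we used $|Y|+|Y^*|\le|Y-Y^*|+2\Theta$.

To handle the terms containing $\nabla A$, multiply Simons' inequality (2.2) by $(f\underline w)^2$ and integrate by parts. Since $|\nabla\log\underline w|^2\le2\Theta^2$ almost everywhere,
$$\int_\Sigma f^2\underline w^2|\nabla A|^2\le C\int_\Sigma\big(\alpha^4f^2\underline w^2+\alpha^2|\nabla(f\underline w)|^2\big)\le C\Big(\mathcal E(f)+\int_\Sigma f^2\Theta^2\Big).$$
Altogether,
$$\int_\Sigma f^2\big(V+(1-C\varepsilon)\Theta^2\big)\le2\int_\Sigma|f||\nabla f|\Theta+C\varepsilon\,\mathcal E(f)+C_\varepsilon\int_T\alpha^2f^2 .$$
Young's inequality removes $\Theta$. Choosing $\varepsilon$ small and renaming $\varepsilon/3$ completes the proof. ∎

## 5. A covering by stable balls and annuli

Fix $0<r_1\le r_0$. With $r=\operatorname{dist}(o,\cdot)$ for some $o\in M$, a *piece* is a stable set of one of two kinds:

- an annulus $\{\tau<r<R\}$ with $0<4\tau\le R\le r_1$;
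- a ball $\{r<R\}$ with $R\le r_1$, in which case we put $\tau=0$.

Its *core* is $\{2\tau\le r\le R/2\}$.

**Lemma 3.** *There are at most $C(1+k)$ pieces whose cores cover $M$, such that every point lies in at most $C$ pieces. Here $C=C(M,g,r_1)$.*

*Proof.* Consider unstable balls of dyadic radius at most $r_1$. Their radii have a positive lower bound, depending on $\Sigma$. Successively choose one of least radius that is disjoint from those already chosen. This stops after at most $k$ steps.

Form a finite set $F$ by taking two points from each chosen ball, together with a fixed finite set having two points in every ball of radius $r_1$. Then $|F|\le C(1+k)$.

Let $s(x)\le r_1$ be the distance from $x$ to the second nearest point of $F$. This function is positive and $1$-Lipschitz. The ball $B(x,s(x)/6)$ is stable. Indeed, take a dyadic $t\in[s(x)/6,s(x)/3)$. If $B(x,t)$ were unstable, it would meet a chosen ball of radius at most $t$, and $B(x,3t)$ would contain two points of $F$.

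Choose a maximal disjoint family of balls $B(x_a,s_a/100)$, where $s_a=s(x_a)$. By the Lipschitz property and volume comparison, the pieces $B_a=B(x_a,s_a/6)$ have bounded overlap, and their cores cover $M$. Put $Q_a=F\cap B(x_a,100s_a)$. Call $a$ *crowded* if $\operatorname{diam}Q_a\ge s_a/100$.

*There are at most $C|F|$ crowded indices.* Order $F$ so that each $p_j$ is a point farthest from $\{p_1,\dots,p_{j-1}\}$, at distance $\rho_j$, with $\rho_1=\infty$. Every point of $F$ is within $t$ of $\{p_j:\rho_j\ge t\}$. For crowded $a$, apply this with $t=s_a/300$ to two points realizing $\operatorname{diam}Q_a$. We obtain $p_i,p_j\in B(x_a,101s_a)$ with $i<j$ and
$$s_a/300\le\rho_j\le\operatorname{dist}(p_i,p_j)\le202s_a.$$
By disjointness and volume comparison, each $j$ arises from at most $C$ indices $a$. We keep all crowded $B_a$.

*The remaining balls lie in few annuli.* Call $Q\subsetneq F$ a *cluster* if $|Q|\ge2$ and
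$$\operatorname{gap}Q:=\operatorname{dist}(Q,F\setminus Q)>100\operatorname{diam}Q.$$
Two clusters are nested or disjoint, so there are at most $|F|$ of them. Since $M$ is connected, $\operatorname{gap}Q\le2r_1$. Let $r$ be the distance from a chosen point of $Q$, and set
$$\mathcal A_Q=\{10\operatorname{diam}Q<r<\operatorname{gap}Q/10\}.$$
For $x\in\mathcal A_Q$ we have $0.9r\le s(x)\le1.1r$ and $Q=F\cap B(x,2s(x))$. Hence these annuli are pairwise disjoint.

If $a$ is not crowded, all points of $Q_a$ have distance between $0.99s_a$ and $1.01s_a$ from $x_a$. Also $Q_a\ne F$, since $F$ is $r_1$-dense. So $Q_a$ is a cluster with gap at least $98s_a$, and $B_a\subset\mathcal A_{Q_a}$.

*Subdividing the annuli.* Write $\mathcal A_Q=\{t_0<r<t_*\}$. Given $t_i<t_*$, let $t_{i+1}$ be the first of the numbers $\min(2^jt_i,t_*)$, $j\ge1$, for which $\{t_i<r<t_{i+1}\}$ is unstable. If there is none, put $t_{i+1}=t_*$. The unstable annuli so obtained are disjoint. Hence, over all clusters, there are at most $k+2|F|$ radii $t_i$.

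Each set $\{t_i<r<t_{i+1}/2\}$ is stable, and we keep it as a piece if $t_{i+1}\ge8t_i$. A point of $\mathcal A_Q$ outside the cores of these pieces satisfies $t_i/4\le r\le2t_i$ for some $i$. There $s$ is comparable to $t_i$. So for each $t_i$, these points are covered by the cores of at most $C$ balls $B_a$, which we also keep. ∎

## 6. Subsolutions on a piece

In this section $n\ge3$, and $D$ is the intersection of $\Sigma$ with a piece. Minimality gives
$$\Delta\log r\ge(n-2-Cr)/r^2.\tag{6.1}$$
For small $r_1$ the right side is at least $1/(2r^2)$. Integration by parts, followed by stability, gives for $z\in H^1_0(D)$
$$\int\frac{z^2}{r^2}\le16\int|\nabla z|^2,\qquad\int\alpha^2z^2\le(1+Cr_1^2)\int|\nabla z|^2.\tag{6.2}$$

For a small $\delta>0$, define the weight
$$\psi=R\ \text{ on a ball},\qquad\psi=\frac r{h(r)},\quad h(r)=\Big(\frac\tau r\Big)^\delta+\Big(\frac rR\Big)^\delta\ \text{ on an annulus}.$$
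Let $\chi(r)\in[0,1]$ be a standard cutoff, compactly supported in the piece and equal to $1$ on its core, with $r|\chi'|+r^2|\chi''|\le C$. Put $\phi=\chi\psi$. Off the core, $\psi$ is comparable to $r$. Hence
$$0\le\phi\le r_1,\qquad|\nabla\phi|\le C(1+\phi/r).\tag{6.3}$$

**Lemma 4.** *If $\delta$ and $r_1$ are small enough, depending only on $(M,g)$, then every $v\in H^1(D)\cap H^2_{\rm loc}(D)$ satisfies*
$$\int_D\alpha^4\phi^2v^2\le C\int_D\phi^2(\Delta v)^2+C\,\mathcal E_D(v).$$

*Proof.* Put $\kappa=(1-\delta)/(n-1)$. We first show that
$$|\nabla\phi|^2-\kappa\phi\Delta\phi\le C+C(\delta+r_1)\phi^2/r^2,\tag{6.4}$$
with $C$ independent of $\delta$ and $r_1$. On a ball, and off the core of an annulus, the left side is at most $C$.

On the core of an annulus, $a=r\psi'/\psi$ satisfies $|a-1|\le\delta$ and $|ra'|\le\delta^2$. By (6.1), the left side of (6.4) is
$$\psi^2\big((1-\kappa)|\nabla\log\psi|^2-\kappa\Delta\log\psi\big)\le\frac{\psi^2}{r^2}\big((1-\kappa)a^2-\kappa a(n-2-Cr)+\delta^2\big).$$
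Since $1-\kappa-\kappa(n-2)=\delta$, this proves (6.4).

Let $C_0$ dominate the constant in (2.1) and the constant in (2.3) for the parameter $1/(n-1)<2/n$. For locally Lipschitz $u$ and $z=\phi u$, define
$$\mathcal Q(u)=\int\Big((1+\kappa)\phi^2|\nabla u|^2+2\phi u\langle\nabla\phi,\nabla u\rangle-(\alpha^2+C_0)z^2\Big).$$
Integration by parts gives
$$\mathcal Q(u)=\int\Big((1+\kappa)|\nabla z|^2-(\alpha^2+C_0)z^2-u^2\big(|\nabla\phi|^2-\kappa\phi\Delta\phi\big)\Big).$$
By (6.2) and (6.4), we can fix $\delta$ so that, for all small $r_1$,
$$\mathcal Q(u)\ge c\int|\nabla z|^2-C\int_{\operatorname{supp}\phi}u^2.$$
Using (6.2) and (6.3) once more,
$$\int\big(\alpha^2\phi^2u^2+\phi^2|\nabla u|^2+u^2|\nabla\phi|^2\big)\le C_1\mathcal Q(u)+C\int_{\operatorname{supp}\phi}u^2.\tag{6.5}$$

By approximation near $\operatorname{supp}\phi$, we may assume $v$ is smooth. First take $u=|\nabla v|$. Since $\kappa<1/(n-1)$, the refined Kato inequality gives $|\nabla^2v|^2\ge(1+\kappa)|\nabla u|^2-C(\Delta v)^2$. Integrate Bochner's formula against $\phi^2$ and use (2.1):
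$$\mathcal Q(u)\le C\int\phi^2(\Delta v)^2+2\int\phi|\Delta v|\,u|\nabla\phi| .$$
By (6.5) and Young's inequality,
$$\int\alpha^2\phi^2|\nabla v|^2\le C\int\phi^2(\Delta v)^2+C\,\mathcal E_D(v).\tag{6.6}$$

Next take $u=\alpha v$. Multiply (2.3) by $\phi^2v^2$, integrate by parts, and substitute $v\nabla\alpha=\nabla u-\alpha\nabla v$. This gives
$$\mathcal Q(u)\le C\int\alpha\phi|\nabla v|\big(\phi|\nabla u|+|u||\nabla\phi|+\alpha\phi|\nabla v|\big).$$
Now (6.5), Young's inequality and (6.6) prove the lemma. ∎

Fix parameters
$$0<\beta\le1,\qquad0<\theta<2-\beta,\qquad K\ge0,$$
and put $W=\theta\alpha^2+K$. Call a smooth positive function $f$ on $\Sigma$ *admissible* if
$$f\Delta f\ge(1-\beta)|\nabla f|^2-Wf^2,\quad\text{equivalently}\quad-\Delta f^\beta\le\beta Wf^\beta.\tag{6.7}$$
From now on, constants may depend on $\beta,\theta,K$. With $C$ from (6.2), fix $r_1$ so small that Lemma 4 holds and
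$$\vartheta:=\frac{(1+Cr_1^2)(\theta+Kr_1^2)}{2-\beta}<1.$$

**Lemma 5.** *For every $\eta>0$ there is $\Lambda$, independent of $\Sigma$ and of the piece, such that every admissible $f$ satisfies*
$$\int_{D\cap\{\alpha\phi>\Lambda\}}\alpha^2f^2\le\eta\,\mathcal E_D(f).$$

*Proof.* Normalize $\mathcal E_D(f)=1$. Put $q=2/\beta$, and let $\|\cdot\|$ be the norm of $L^q(D,\alpha^2\,d\mathrm{vol})$. For $\Lambda\ge1$ set
$$Z_\Lambda=D\cap\{\alpha\phi>\Lambda\},\qquad m(\Lambda)=\|f^\beta\mathbf 1_{Z_\Lambda}\|\le1.$$
We must show that $m(\Lambda)\to0$ uniformly as $\Lambda\to\infty$.

By (6.2), we can solve
$$-\Delta v=Wf\,\mathbf 1_{D\setminus Z_\Lambda},\qquad v-f\in H^1_0(D).$$
Then $v\in H^2_{\rm loc}(D)$, and $v\ge\min_\Sigma f>0$ by the weak maximum principle. Testing with $v-f$ and using (6.2) gives $\mathcal E_D(v)\le C$. Also $\int\phi^2(\Delta v)^2\le C\Lambda^2$. By Lemma 4, for $L\ge1$,
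$$\int_{Z_{L\Lambda}}\alpha^2v^2\le(L\Lambda)^{-2}\int\alpha^4\phi^2v^2\le CL^{-2}.\tag{6.8}$$

Let $u=(f^\beta-v^\beta)_+\in H^1_0(D)\cap L^\infty$. By concavity, $-\Delta v^\beta\ge\beta v^{\beta-1}Wf\,\mathbf 1_{D\setminus Z_\Lambda}$ weakly. Where $u>0$ we have $v^{\beta-1}f\ge f^\beta$. Subtract this inequality from (6.7) and test with $u^{q-1}$. Since $4(q-1)/q^2=\beta(2-\beta)$, we obtain
$$(2-\beta)\int|\nabla u^{q/2}|^2\le\int_{Z_\Lambda}Wf^\beta u^{q-1}.$$
On $Z_\Lambda$ we have $\alpha\ge1/r_1$, so $W\le(\theta+Kr_1^2)\alpha^2$ there. By (6.2) and Hölder's inequality, $\|u\|\le\vartheta\,m(\Lambda)$.

Since $f^\beta\le u+v^\beta$, estimate (6.8) yields
$$m(L\Lambda)\le\vartheta\,m(\Lambda)+CL^{-2/q}.$$
Therefore $m(L^j)\le\vartheta^j+CL^{-2/q}/(1-\vartheta)$. Take $L$ and $j$ large. ∎

## 7. Proofs of the theorems for $n\ge3$

**Proposition 6.** *Let $n\ge3$, and fix $\beta,\theta,K$ as above. There is a measurable set $G\subset\Sigma$ with*
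$$\int_G\alpha^n\le C(1+k),\qquad\int_G\alpha^{-1}\le C,\tag{7.1}$$
*such that every admissible $f$ satisfies*
$$\mathcal E(f)\le C\int_G\alpha^2f^2+C\int_\Sigma f^2.\tag{7.2}$$
*If $\operatorname{Ric}_M>0$, then also*
$$\int_\Sigma\alpha^2\le C\int_G\alpha^2.\tag{7.3}$$

*Proof.* Integrating (6.7) gives
$$\int|\nabla f|^2\le\frac\theta{2-\beta}\int\alpha^2f^2+C\int f^2 .$$
We have $\theta/(2-\beta)<1$ and $V\ge\alpha^2-C$. So Proposition 2, with $\eta$ small, gives a fixed $\varepsilon$ for which
$$\mathcal E(f)\le C\int_{T_\varepsilon}\alpha^2f^2+C\int_\Sigma f^2.\tag{7.4}$$
If $\operatorname{Ric}_M>0$, then $V\ge c\alpha^2$. After decreasing $\varepsilon$, Proposition 2 with $f=1$ also gives
$$\mathcal E(1)\le C\int_{T_\varepsilon}\alpha^2.\tag{7.5}$$

Take the pieces of Lemma 3, with weights $\psi_j$. Let $G_j$ be the set of points of $T_\varepsilon$ in the $j$-th core at which $\alpha\psi_j\le\Lambda$, and let $G=\bigcup_jG_j$. The cores cover $M$ and the pieces have bounded overlap. So for any $\eta'>0$, Lemma 5 provides $\Lambda$ such that
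$$\int_{T_\varepsilon\setminus G}\alpha^2f^2\le\eta'\,\mathcal E(f)$$
for all admissible $f$, including $f=1$. Fix $\eta'$ small enough to absorb this term in (7.4) and (7.5). This proves (7.2) and (7.3).

On $G$ we have $\alpha^{-1}\le d/\varepsilon$, so (3.2) gives $\int_G\alpha^{-1}\le C$. It remains to show that $\int_{G_j}\alpha^n\le C$ for each $j$. On $G_j$,
$$\alpha\le\Lambda/\psi_j,\qquad d\ge\varepsilon\psi_j/\Lambda.$$
For a ball, (3.2) gives $|G_j|\le CR^n$, while $\alpha\le\Lambda/R$.

For an annulus, $\psi_j\ge r/2$, so (3.2) gives $|G_j\cap\{t\le r<2t\}|\le Ct^n$. On this set $\alpha\le Ch(t)/t$. Summing over $t=2^i\tau\in[\tau,R]$,
$$\int_{G_j}\alpha^n\le C\sum_t\big((\tau/t)^\delta+(t/R)^\delta\big)^n\le C.\qquad∎$$

**Proof of Theorem B.** Let $\omega$ be a harmonic one-form. By Bochner's formula and (2.1), the function $f=(|\omega|^2+t^2)^{1/2}$ is admissible for every $t>0$, with $\beta=1$, $\theta=(n-1)/n$ and a fixed $K$. Letting $t\to0$ in (7.2),
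$$\int\alpha^2|\omega|^2\le C\int(1+\alpha^2\mathbf 1_G)|\omega|^2 .$$
The integrated Bochner formula also gives $\int|\nabla\omega|^2\le C\int\alpha^2|\omega|^2$.

View the vector field dual to $\omega$ as a map $X:\Sigma\to\mathbb R^m$. Then $|dX|^2\le|\nabla\omega|^2+C\alpha^2|\omega|^2$. Hence, for $\omega\ne0$,
$$\int(|dX|^2+|X|^2)<\int U|X|^2,\qquad U=C(1+\alpha^2\mathbf 1_G).$$
The potential $U$ does not depend on $\omega$. So the direct sum of $m$ copies of $-\Delta+1-U$ has at least $b_1(\Sigma;\mathbb R)$ negative eigenvalues. By (2.4), (7.1) and $|\Sigma|\ge c$,
$$b_1(\Sigma;\mathbb R)\le Cm\int U^{n/2}\le C(|\Sigma|+k).\qquad∎$$

**Proof of Theorem A.** By (7.3), Hölder's inequality and (7.1),
$$\int_\Sigma\alpha^2\le C\Big(\int_G\alpha^n\Big)^{\frac3{n+1}}\Big(\int_G\alpha^{-1}\Big)^{\frac{n-2}{n+1}}\le C(1+k)^{\frac3{n+1}}.$$
In particular $|\Sigma|\le C(1+k)$, and Theorem B gives $b_1\le C(1+k)$. If $\Sigma$ is two-sided, its unit normal has second variation $-\int V<0$, so $k\ge1$. ∎

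**Proof of Theorem C.** Let $3\le n\le5$ and $\theta=(n-2)/2$. By (2.3), the function $f=\alpha^\theta$ satisfies (6.7) with $\beta=(1-\kappa)/\theta$ and a fixed $K$. As $\kappa\uparrow2/n$ we have $\beta\to2/n$, and
$$\frac{n-2}2<2-\frac2n\qquad(n=3,4,5).$$
So $f$ is admissible for a suitable fixed $\kappa$. By (7.1) and (7.2),
$$\int\alpha^n\le C(1+k)+C\int\alpha^{n-2}\le C(1+k)+\tfrac12\int\alpha^n+C|\Sigma| .$$
Hence $\int\alpha^n\le C(k+|\Sigma|)$.

By the Chern–Lashof inequality [CL], the sum of the Betti numbers over any field is at most the normalized total absolute curvature of $\Sigma\subset\mathbb R^m$. That quantity is at most $C\int\alpha^n$. ∎

## 8. The case $n=2$

Sections 3–5 apply when $n=2$. We replace §6 by two known results on two-sided stable minimal surfaces.

- Schoen's estimate [Sc]: $|A|\le C/\min(1,\rho)$, where $\rho$ is the intrinsic distance to the boundary.
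- The Stability Lemma of Meeks–Pérez–Ros [MPR]: such a surface immersed in $\mathbb R^3\setminus\{0\}$ and complete away from the origin is flat.

Fix $\varepsilon>0$ and take $r_1=r_0$. We claim that $\int\alpha^2\le C_\varepsilon$ over the part of $T_\varepsilon$ in any core.

On the core of a ball, $\alpha\le C/R$. So $d\ge cR$ on $T_\varepsilon$, and (3.2) proves the claim. On the core of an annulus $\alpha\le C/r$, and the same argument bounds the contribution of each dyadic shell.

For every $\eta>0$ there is $L=L(M,g,\eta)$ such that $r\alpha\le\eta$ on the middle region $\{L\tau\le r\le R/L\}$. Otherwise, rescale a sequence of counterexamples so that the offending points have $r=1$. By Schoen's estimate, a pointed subsequence converges to a nonflat two-sided stable minimal immersion in $\mathbb R^3\setminus\{0\}$ that is complete away from the origin. This contradicts the Stability Lemma.

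If $T_\varepsilon$ meets the middle region, choose a point $x$ of the intersection with $r(x)$ maximal. Then $d(x)\ge\varepsilon r(x)/\eta$. For small $\eta$, the ball $B(x,c\,d(x))$ of Lemma 1 contains the whole intersection, which therefore contributes at most $C$. Only $O(\log L)$ dyadic shells remain. This proves the claim.

By Lemma 3, $\int_{T_\varepsilon}\alpha^2\le C_\varepsilon(1+k)$. Proposition 2 with $f=1$ now gives $\int_\Sigma\alpha^2\le C(k+|\Sigma|)$ in general, and $\int_\Sigma\alpha^2\le C(1+k)$ when $\operatorname{Ric}_M>0$. Together with the Chern–Lashof inequality, this proves Theorems A, B and C for $n=2$. ∎
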